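\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\O{{\mathscr O}}
\def\M{{\mathscr M}}\def\X{{\mathscr X}}\def\PP{{\bf P}}
\def\B{{\bf B}}\def\A{{\bf A}}\def\BB{{\mathbb B}}\def\AAA{{\mathbb A}}
\def\wot{\,\widehat\otimes\,}\def\RG{{\rm R}\Gamma}
\def\Hom{{\rm Hom}}\def\Ext{{\rm Ext}}\def\WD{{\rm WD}}
\def\HK{{\rm HK}}\def\dR{{\rm dR}}\def\et{\text{\rm\'et}}
\def\cG{\check G}\def\bC{\breve C}

\begin{document}
\title[The Drinfeld tower and unitary completions]
{$p$-adic cohomology of the Drinfeld tower and unitary completions
of supercuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
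Let $F$ be a finite extension of $\Q_p$ and let $n\geq 2$. To an admissible
unitary Banach representation $\Pi$ of ${\rm GL}_n(F)$ containing a locally
algebraic supercuspidal representation with multiplicity $m$ we attach, by a
local construction, a Galois representation of dimension $nm$. We prove that it
is potentially crystalline, that its Weil--Deligne representation is the one
given by the classical local Langlands correspondence, and that it occurs,
together with the dual of $\Pi$, in the $p$-adic \'etale cohomology of the
Drinfeld tower. As an application, the norm induced on a supercuspidal
representation by a space of $p$-adic automorphic forms determines the local
Galois representation, including its Hodge filtration.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $p$ be a prime, let $F$ be a finite extension of $\Q_p$ with uniformizer
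$\varpi$, and let $C$ be the completion of an algebraic closure of $F$. We write
$G_F\supset W_F\supset I_F$ for the Galois, Weil and inertia groups. Let
$n\geq2$ and $d=n-1$. Put $G={\rm GL}_n(F)$, and let $\cG$ be the unit group of
the division algebra of invariant $1/n$ over $F$. Representations have
coefficients in a sufficiently large finite extension $L\subset C$ of $\Q_p$.

\subsection{From Banach representations to Galois representations}
The Drinfeld tower is a tower of coverings of the complement $\Omega$ of the
rational hyperplanes in $\PP^d$. For $n=2$, Colmez, Dospinescu and Nizio{\l}
describe its $p$-adic pro-\'etale cohomology by means of the de Rham complex and
Hyodo--Kato cohomology \cite[th.\,0.7]{CDN2}. For ${\rm GL}_2(\Q_p)$ they show
\cite{CDN1} that its \'etale cohomology realizes the $p$-adic local Langlands
correspondence for de Rham representations of supercuspidal type. For other
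groups no such correspondence is available. Our aim is to use the tower to
construct one direction of it, for all $n$ and all $F$.

\subsubsection{Compatibility with the classical correspondence}
We fix the following data.

$\bullet$ An absolutely irreducible smooth supercuspidal representation $\pi$
of $G$. We write $\rho$ for the representation of $\cG$ attached to it by the
Jacquet--Langlands correspondence, and
$\sigma(\pi)={\rm rec}(\pi\otimes|\det|^{-d/2})$ for its Langlands parameter.

$\bullet$ An irreducible algebraic representation
$W=\otimes_{\kappa:F\to L}W_\kappa$ of $G$, of highest weight
$(\lambda_{\kappa,1}\geq\dots\geq\lambda_{\kappa,n})_\kappa$. We write
$\check W$ for the representation of $\cG$ with the same highest weight, and put
$h_{\kappa,i}=\lambda_{\kappa,i}-i+1$.

We assume that the central character of $\pi\otimes W$ is unitary, so that
$\tau=\rho\otimes\check W$ is a unitary representation of $\cG$.

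Let $\M_\infty$ be the tower at infinite level over $C$, and let
$\X=[\M_\infty/(G\times\cG)]$. If $\Pi$ is an admissible unitary Banach
representation of $G$, then $\Pi\otimes\tau^*$ defines a sheaf on $\X$. We set
$$V^i(\Pi)=H^i(\X,\Pi\otimes\tau^*),\qquad V(\Pi)=V^d(\Pi),$$
and
$\Ext^a_G(\pi\otimes W,\Pi)=H^a_{\rm cont}(G,\Hom_L(\pi\otimes W,\Pi))$.

\begin{theo}\label{main}
Let $\Pi$ be an admissible unitary Banach representation of $G$.

{\rm (i)} Each $V^i(\Pi)$ is a finite-dimensional potentially crystalline
representation of $G_F$ and, functorially in $\Pi$,
$$\WD(V^i(\Pi))\cong\sigma(\pi)\otimes\Ext_G^{i-d}(\pi\otimes W,\Pi).$$
In particular, if $m=\dim\Hom_G(\pi\otimes W,\Pi)$, then
$$\dim V(\Pi)=nm\quad\text{and}\quad\WD(V(\Pi))\cong\sigma(\pi)^{\oplus m}.$$

{\rm (ii)} The $\kappa$-labelled Hodge--Tate weights of $V^i(\Pi)$ belong to
$\{h_{\kappa,1},\dots,h_{\kappa,n}\}$. The sum of all the labelled weights of
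$V(\Pi)$ is $m\sum_{\kappa,j}h_{\kappa,j}$.
\end{theo}

\begin{rema}\label{rem1}
(i) The representation $\Pi$ need not be of global origin or have an
infinitesimal character, and nothing is assumed about its reduction modulo $p$.

(ii) The functor $V$ is left exact, and $V(\Pi)$ depends only on the closure in
$\Pi$ of its $\pi\otimes W$-isotypic subspace. Thus an invariant norm on
$\pi\otimes W$ with admissible completion and $m=1$ produces an admissible
filtration on the $(\varphi,G_F)$-module attached to $\sigma(\pi)$. This is the
relation between norms and filtrations that underlies the conjecture of Breuil
and Schneider \cite{BS}.

(iii) For ${\rm GL}_2(\Q_p)$ the Galois representation is given by Colmez's
functor. The compatibility of that functor with the classical correspondence is
due to Colmez and Emerton (see \cite{CDP}), and their proof uses completed
cohomology.

(iv) Let $S^b(\Pi)$ be the representations of $\cG\times G_F$ defined by
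Scholze \cite{S2}. The presentation $\X=[\PP^d_C/\cG]$ gives a spectral sequence
$$H^a_{\rm cont}(\cG,\tau^*\otimes S^b(\Pi))\Longrightarrow V^{a+b}(\Pi).$$
Hence Scholze's functors do not all vanish on a $\Pi$ containing $\pi\otimes W$.
If $S^b(\Pi)=0$ for $b<d$, then $V(\Pi)=\Hom_{\cG}(\tau,S^d(\Pi))$, and the
theorem computes these locally algebraic vectors.

(v) If $m=1$ and $\lambda$ avoids a finite union of hyperplanes, part (ii) of
the theorem forces each $h_{\kappa,j}$ to occur exactly once. For
${\rm GL}_3(\Q_p)$ the condition is $h_1+h_3\neq2h_2$. We do not determine the
multiplicities of the weights in general.
\end{rema}

\subsubsection{\'Etale cohomology}
The representation $\tau^*$ defines a $G$-equivariant local system on $\Omega$.
If $W$ is trivial, $H^d_\et(\Omega_C,\tau^*)$ is the multiplicity space of
$\rho$ in the $p$-adic \'etale cohomology of the tower.

\begin{theo}\label{etale}
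There is a natural $W_F$-equivariant injection
$$V(\Pi)\hookrightarrow\Hom_G(\Pi^*,H^d_\et(\Omega_C,\tau^*)).$$
If $m=1$ and $\pi\otimes W$ is dense in $\Pi$, it gives a
$W_F\times G$-equivariant injection
$$V(\Pi)\otimes_L\Pi^*\hookrightarrow H^d_\et(\Omega_C,\tau^*).$$
\end{theo}

\begin{rema}
For ${\rm GL}_2(\Q_p)$ more is known: $\Pi^*$ is the whole multiplicity space of
$V(\Pi)$. This is the main result of \cite{CDN1}, which builds on \cite{DL}; it
was extended to arbitrary weight by Vanhaecke \cite{Va}. We do not prove this
for other groups. Nor do we determine the image or the fibres of
$\Pi\mapsto V(\Pi)$.
\end{rema}

\subsubsection{Norms and Hodge filtrations}
Let $\widehat S$ be the Banach space of $p$-adic automorphic forms on a definite
unitary group with a factor $G$ at a place $v\mid p$, in the setting of $p$-adic
uniformization (\S\,\ref{global}). Let $\mathfrak p$ be a system of Hecke
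eigenvalues, and let $r_v$ be the associated $n$-dimensional representation of
$G_F$.

\begin{theo}\label{norm}
Let $\Pi$ be the closure of a copy of $\pi\otimes W$ in
$\widehat S[\mathfrak p]$. Then $V(\Pi)\neq0$, and all its Jordan--H\"older
factors are isomorphic to $r_v$. In particular, the equivalence class of the
norm induced on $\pi\otimes W$ determines $r_v$.
\end{theo}

\begin{rema}
The representation $\pi\otimes W$ by itself determines only the Weil--Deligne
representation and the weights of $r_v$. Scholze \cite{S2} and Liu--Qian
\cite{LQ} recover local Galois representations by applying Scholze's functors to
Hecke eigenspaces. For $n=2$, Qiu and Su \cite{QS} recover the Hodge filtration
from a locally analytic subrepresentation.
\end{rema}

\subsection{Proofs}
Let $\B$ be the ring of functions on the standard $\Z$-covering of the
Fargues--Fontaine curve, and let $\BB$ be the corresponding period sheaf. We
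compute $H^i(\X,\BB\wot\Pi\otimes\tau^*)$ from each of the two presentations
$$[\PP^d_C/\cG]=\X=[\Omega_C/G].$$

$\bullet$ The space $\PP^d$ is proper and $\cG$ is compact modulo its centre.
Scholze's finiteness theorem gives $V^i(\Pi)\otimes\B$ (prop.\,\ref{LT}). This
is where the unitarity of $\Pi$ is used.

$\bullet$ The space $\Omega$ is Stein. The differential forms which make its
pro-\'etale cohomology so large contribute only $t$-torsion to the cohomology of
$\BB$. After inverting $t$ only Hyodo--Kato cohomology remains, and its
$\rho$-part is a sum of copies of $\pi^*$, placed in degree $d$
(th.\,\ref{HK}). We obtain $D\otimes\B[\frac1t]\otimes\Ext_G^{i-d}$ for a
module $D$ of rank $n$ independent of $\Pi$ (prop.\,\ref{Dr}).

Comparing the two results gives a crystalline comparison theorem for the stack
$\X$. The use of period sheaves to pass from one tower to the other goes back to
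\cite{DR,DN}.

\subsection{Some notation and definitions}
\subsubsection{Weil group actions}
Uniformizers correspond to geometric Frobenius elements, and the cyclotomic
character has Hodge--Tate weight $1$. We fix a prime $\ell\neq p$ and an
isomorphism $\overline\Q_p\cong\overline\Q_\ell$.

Put $\bC=W(\overline{\bf F}_p)[\frac1p]$. If $w\in W_F$ induces
$x\mapsto x^{p^\nu}$ on $\overline{\bf F}_p$, we let it act on period rings and
on Hyodo--Kato cohomology by $w\circ\varphi^{-\nu}$. This action is
$\bC$-linear.

A {\it $(\varphi,W_F)$-module} is a finite free $L\otimes_{\Q_p}\bC$-module $D$
with a bijective semilinear $\varphi$ and a commuting linear action of $W_F$,
trivial on an open subgroup of $I_F$. We put $\WD(D)=C\otimes_{L\otimes\bC}D$.
If $V$ is potentially crystalline, then $\WD(V)$ is by definition $\WD(D)$ for
$D=\varinjlim_I(V\otimes\B_{\rm cris})^I$, where $I$ runs through the open
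subgroups of $I_F$.

\subsubsection{Period sheaves}\label{periods}
Cohomology is taken for the $v$-topology. For $N\geq1$, let $\A_N$ be the
$p$-adic completion of $\A_{\inf}[p^N/[p^\flat],[p^\flat]^N/p]$. Put
$\B_N=\A_N[\frac1p]$ and $\B=\varprojlim\B_N$. Replacing $\A_N$ by
$W(R^{\flat+})\wot_{\A_{\inf}}\A_N$, for ${\rm Spa}(R,R^+)$ affinoid perfectoid
over $C$, defines the sheaves $\AAA_N$, $\BB_N$ and $\BB$.

If $E$ is a Banach space, $\BB_N\wot E$ and $\BB\wot E$ are acyclic on affinoid
perfectoids, and $\BB\wot E={\rm R}\varprojlim\BB_N\wot E$. Indeed this holds for
$E=\Q_p$ \cite[\S\,II.2]{FS}, and $\wot E$ preserves exact complexes of
Fr\'echet spaces.

\subsubsection{Solid vector spaces}\label{solid}
We write $\underline H^b(Y,\mathscr F)$ for the condensed group associated with
$S\mapsto H^b(Y\times S,\mathscr F)$, where $S$ is profinite. We use the
following facts (see \cite[\S\,2]{DN}). The functor from Fr\'echet spaces to
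solid $\Q_p$-vector spaces is exact and takes $\wot$ to the solid tensor
product. Fr\'echet spaces are flat. Evaluation on a profinite set is exact on
solid groups.

\section{The two towers}
In this chapter we recall the geometry and the $\ell$-adic cohomology of
$\M_\infty$. We then prove three lemmas on the sheaves attached to $\tau$.

\subsection{The space at infinite level}\label{tower}
Let $\M_\infty$ be the diamond over $C$ which classifies injections
$\alpha:\O^n\to\O(1/n)$ on the Fargues--Fontaine curve of $F$, with cokernel a
line bundle on the divisor defined by the untilt. An element $(g,h)\in G\times\cG$
acts by $\alpha\mapsto h\alpha g^{-1}$. The period maps
$$\PP^d_C\longleftarrow\M_\infty\longrightarrow\Omega_C$$
are respectively a $G$-torsor and a $\cG$-torsor \cite{SW}. A Banach
representation of $G\times\cG$ defines, by descent from $\M_\infty$, sheaves on
$\X$, $\PP^d_C$ and $\Omega_C$, which we denote by the same letter.

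The moduli problem comes by base change along the $W_F$-torsor
${\rm Spd}\,C\to{\rm Div}^1$ of \cite{FS}. So $W_F$ acts on $\M_\infty$ over
$\overline{\bf F}_p$, commutes with $G\times\cG$, and preserves the universal
$\alpha$. This action is the usual Weil descent datum composed with a power of
the absolute Frobenius. It therefore induces the usual action on \'etale
cohomology, and the linearized action on the cohomology of $\BB$.

Non-abelian Lubin--Tate theory (Harris--Taylor, Boyer, Faltings, Fargues; see
\cite{HT,Da} and \cite[\S\,IX.7]{FS}) gives, with $\rho$ viewed as a
$\overline\Q_\ell$-sheaf,
\begin{equation}\label{NALT}
H^b_c(\Omega_C,\rho)=0\quad(b\neq d),\qquad
H^d_c(\Omega_C,\rho)(d)\cong\pi\otimes\sigma(\pi)^*.
\end{equation}
We use this formula as the definition of the irreducible $n$-dimensional
representation $\sigma(\pi)$.

\begin{lemm}\label{twist}
Let $\eta$ be an unramified character of $F^\times$. The sheaf
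$(\eta\circ\det)\otimes(\eta\circ{\rm Nrd})^{-1}$ on $\X$ is constant. The group
$W_F$ acts on its sections by an unramified character $\eta'$, and
$\sigma(\pi\otimes\eta\circ\det)=\sigma(\pi)\otimes\eta'$.
\end{lemm}
\begin{proof}
The height is a locally constant function ${\rm ht}:\M_\infty\to\Z$. It is
translated by $v_F({\rm Nrd}\,h)-v_F(\det g)$ under $(g,h)$, and by an
unramified homomorphism to $\Z$ under $W_F$. The function
$\eta(\varpi)^{-{\rm ht}}$ trivializes the sheaf. The same function trivializes
the $\ell$-adic sheaf, so the last assertion follows from \eqref{NALT}.
\end{proof}

\subsection{Algebraic coefficients}
The next lemma says that $\check W$ is isotrivial. For $n=2$ this property is
the starting point of \cite{Va}.

\begin{lemm}\label{iso}
There is a $(\varphi,W_F)$-module $D_W$ of rank $1$, with trivial action of
$W_F$, and an isomorphism of sheaves on $\X$
$$\check W^*\otimes_{\Q_p}\BB[\tfrac1t]\cong
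W^*\otimes_LD_W\otimes_{\bC}\BB[\tfrac1t]$$
commuting with $\varphi$ and $W_F$. After multiplication by a fixed power of
$t$, this isomorphism and its inverse are defined over $\BB$.
\end{lemm}
\begin{proof}
Let ${\bf G}={\rm Res}_{F/\Q_p}{\rm GL}_n$. The bundle $\O(1/n)$ comes from the
isocrystal defined by a basic $b\in{\bf G}(\bC)$, and
$\cG\subset{\bf G}(\bC)$ is its automorphism group. The matrix of $\alpha$ is an
element $\Xi\in{\rm M}_n(F\otimes_{\Q_p}\BB(\M_\infty))$, fixed by $W_F$. Since
$t$ kills the cokernel of $\alpha$, the matrix $t\Xi^{-1}$ also has entries in
$F\otimes\BB$. Applying the representation $W$ to
$\Xi\in{\bf G}(\BB[\frac1t])$ gives an isomorphism
\begin{equation}\label{Xi}
W\otimes_{\Q_p}\BB[\tfrac1t]\cong
(W\otimes_{\Q_p}\bC)\otimes_{\bC}\BB[\tfrac1t]
\end{equation}
with bounded denominators. It is equivariant when $G$ acts on the $W$ on the
left, while $\cG$ and the Frobenius twisted by $b$ act on $W\otimes\bC$ on the
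right.

As $b$ is basic, its twisted centralizer becomes equal to $\bf G$ over $\bC$.
Hence $W\otimes\bC=\check W\otimes_LD_W$, where
$D_W=\Hom_{\cG}(\check W,W\otimes\bC)$ is free of rank $1$. Dualizing
\eqref{Xi} gives the lemma.
\end{proof}

Modules over $L\otimes_{\Q_p}F$ decompose according to the embeddings $\kappa$.
We denote the components by an index $\kappa$.

\begin{lemm}\label{kostant}
If $U\subset\Omega_{\breve F}$ is an affinoid open and
$-j\notin\{h_{\kappa,1},\dots,h_{\kappa,n}\}$, then
$\RG(U,\tau^*\otimes_{\Q_p}\widehat\O(j))_\kappa=0$.
\end{lemm}
\begin{proof}
Replacing $U$ by a finite \'etale Galois covering, of whose cohomology that of
$U$ is a summand, we may replace $\tau$ by $\check W$.

Give $F^n\otimes_F\O_\Omega$ the filtration in which ${\rm Fil}^0$ is everything,
${\rm Fil}^1$ is the tautological line and ${\rm Fil}^2=0$. It induces a
filtration on $\mathscr W=W^*\otimes_{\Q_p}\O_\Omega$; on $\mathscr W_\kappa$
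only the factor $W_\kappa^*$ is affected. The local system $\check W^*$ is de
Rham, associated with $\mathscr W$ and its trivial connection in the sense of
\cite[\S\,7]{S1}. Indeed, by \eqref{Xi} this amounts to the equality of two
$\BB_\dR^+$-lattices in $W^*\otimes\BB_\dR$. Both are compatible with tensor
operations, and for the standard representation their equality is the definition
of the period map.

By the Poincar\'e lemma, $\check W^*\otimes\widehat\O(j)$ is resolved by
${\rm gr}^j(\mathscr W\otimes\Omega^\bullet\otimes\O\BB_\dR)$. By
\cite[prop.\,6.16]{S1}, the derived direct image of ${\rm gr}^k\O\BB_\dR$ on the
\'etale site is zero for $k\neq0$. For $k=0$ it is $\O$ in each of the degrees
$0$ and $1$. It therefore suffices to show that the $\O$-linear complex
${\rm gr}^j(\mathscr W_\kappa\otimes\Omega^\bullet)$ is exact.

Let $\mathfrak n\subset\mathfrak{gl}_n$ be the abelian subalgebra on which
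$\mu=(1,0,\dots,0)$ has weight $-1$. At each point, our complex is a sum of
copies of the part of $\mu$-weight $j$ of the Chevalley--Eilenberg complex of
$\mathfrak n$ with values in $W_\kappa^*$. By Kostant's theorem \cite{Ko},
$H^{i-1}(\mathfrak n,W_\kappa^*)$ has the single $\mu$-weight
$i-1-\lambda_{\kappa,i}=-h_{\kappa,i}$, for $1\leq i\leq n$. The lemma follows.
\end{proof}

\section{The Lubin--Tate side}
In this chapter we show that $\X$ behaves like a proper variety for coefficients
in an admissible unitary $\Pi$. The starting point is the following result.

\begin{theo}[Scholze {\cite[th.\,3.2]{S2}}]\label{scholze}
Let $\overline\Pi$ be an admissible smooth ${\bf F}_p$-representation of $G$.
Then $H^b(\PP^d_C,\overline\Pi)$ is an admissible smooth representation of
$\cG$, and
$$H^b(\PP^d_C,\overline\Pi)\otimes\O_C/p\to
H^b(\PP^d_C,\overline\Pi\otimes\O^+/p)$$
is an almost isomorphism.
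\end{theo}

Put $E=\Pi\otimes_L\tau^*$, and let $E^\circ$ be the tensor product of invariant
lattices in the two factors. By definition
$V^i(\Pi)=H^i(\X,E^\circ)[\frac1p]$.

\begin{prop}\label{LT}
The space $V^i(\Pi)$ is finite-dimensional, and the action of $W_F$ extends
continuously to $G_F$. The natural maps
$$V^i(\Pi)\otimes_{\Q_p}\B\to H^i(\X,\BB\wot E),\qquad
V^i(\Pi)\otimes_{\Q_p}C\to H^i(\X,\widehat\O\wot E)$$
are isomorphisms, also as condensed groups.
\end{prop}
\begin{proof}
Let $\cG_0$ be the maximal compact subgroup of $\cG$, so that $\cG/\cG_0=\Z$.
Cohomology of $\X$ is obtained from that of $\PP^d_C$ by taking continuous
cohomology of $\cG_0$ and then of $\Z$. In particular it commutes with filtered
colimits of sheaves.

The sheaf $\overline E=E^\circ/p$ on $\PP^d_C$ is a finite sum of copies of the
sheaf attached to $\Pi^\circ/p$, so th.\,\ref{scholze} applies to it. The
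cohomology groups of $\cG_0$ with values in an admissible smooth representation
are finite, since ${\bf F}_p[[\cG_0]]$ is noetherian. They commute with
$\otimes\,\O_C/p$. By the Cartan--Leray spectral sequence, the groups
$H^i(\X,\overline E)$ are finite, and the map
\begin{equation}\label{Z}
\RG(\X,\overline E)\otimes_{{\bf F}_p}Z\to
\RG(\X,\overline E\otimes\O^{\flat+}\otimes_{\O_{C^\flat}}Z)
\end{equation}
is an almost quasi-isomorphism for $Z=\O_{C^\flat}/p^\flat$.

The complex $P=\RG(\X,E^\circ)$ is derived $p$-complete, so its cohomology groups
are finitely generated over $\Z_p$. They are the limits of the finite groups
$H^i(\X,E^\circ/p^k)$. On these $W_F$ acts continuously, hence through a finite
quotient. This proves the first assertion.

By d\'evissage, \eqref{Z} is an almost quasi-isomorphism for
$Z=\O_{C^\flat}/(p^\flat)^N$. The same then holds for $Z=\O_{C^\flat}/a$ with
$a\mid(p^\flat)^N$, because this module is a summand of
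$\O_{C^\flat}/a\otimes^{\rm L}\O_{C^\flat}/(p^\flat)^N$. Every module killed by
$(p^\flat)^N$ is a filtered colimit of finite sums of such modules. So we may
take $Z=\A_N/p$, and then $\O^{\flat+}\otimes Z=\AAA_N/p$.

It follows that the cone of
$$P\otimes_{\Z_p}\A_N\to\RG(\X,\AAA_N\wot E^\circ)$$
is derived $p$-complete and almost zero modulo $p$. It is then almost zero modulo
each $p^k$, and by the Milnor sequence its cohomology is killed by $[p^\flat]$.
This element is invertible in $\B_N$, whence
$V^i(\Pi)\otimes\B_N\cong H^i(\X,\BB_N\wot E)$. We pass to the limit using
${\rm R}^1\varprojlim\B_N=0$.

The case of $\widehat\O$ is the same, with $\O_C$ in place of $\A_N$. Finally,
replacing $\X$ by $\X\times S$ tensors both sides of \eqref{Z} with
$\mathscr C(S,{\bf F}_p)$, which gives the condensed statement.
\end{proof}

\section{Hyodo--Kato cohomology of the Drinfeld tower}
In this chapter we deduce the analogue of \eqref{NALT} for $\ell=p$ from the
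motivic form of the work of Fargues and Scholze. For $n=2$ the result is in
\cite{CDN1,CDN2}; related results in higher dimension are in \cite{DN,Su}. That
the motivic theory applies for $\ell=p$ is pointed out in
\cite[rem.\,2.1]{S4}, and we make no claim of novelty for this chapter.

We assume here that $\varpi$ acts trivially on $\pi$. Then $\pi$ and $\rho$ are
defined over $\overline\Q$, and $\rho$ factors through a finite quotient $\Delta$
of $\cG/\varpi^\Z$. Let $Y\to\Omega_C$ be the corresponding $\Delta$-covering. It
is a smooth Stein space, defined over $F$, with an action of $G/\varpi^\Z$. For a
$\Q_p[\Delta]$-module $H$ we put $H[\rho]=(H\otimes_{\Q_p}\rho^*)^\Delta$.

\subsection{De Rham cohomology}
Let $\mathscr D_{\rm mot}$ denote Berkovich motives \cite{S3} with coefficients
in $\overline\Q$. Let $\mathscr Z$ be the ring of invariant functions on the
space of $n$-dimensional $L$-parameters. We use the following results, and only
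in the next proof.

\smallskip
(a) (\cite[th.\,1.2, th.\,3.1 and the construction of the spectral action]{S4}.)
The motivic sheaves on a stratum ${\rm Bun}_G^b$ are the smooth representations
of $G_b(F)$ in $\mathscr D_{\rm mot}(\overline{\bf F}_p)$. The ring $\mathscr Z$
maps to the centre of $\mathscr D_{\rm mot}({\rm Bun}_G)$, and its action
commutes with Hecke operators. On a basic stratum it acts through a map to the
Bernstein centre which, over $\overline\Q_\ell$, is that of \cite{FS}.

(b) (\cite[th.\,IX.7.4]{FS}.) On an irreducible representation of $G$, the ring
$\mathscr Z$ acts by evaluation at the semisimplified Langlands parameter.

(c) (\cite{Ao,ABLRS}; see \cite[rem.\,2.1]{S4}.) There is a colimit-preserving
de Rham realization of $\mathscr D_{\rm mot}(C)$. It sends $f_!{\bf 1}$ to
$\RG_{\dR,c}(X)$, functorially in the smooth partially proper space
$f:X\to{\rm Spa}\,C$.

\begin{prop}\label{block}
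View $\pi$ and $\rho$ over $C$ by any embedding of $L$. For all $b$, the
representation $(H^b_{\dR,c}(Y)\otimes_C\rho)^\Delta$ of $G$ is a direct sum of
copies of $\pi$.
\end{prop}
\begin{proof}
Let $j$ and $\check\jmath$ be the inclusions in ${\rm Bun}_G$ of the open strata
of $\O^n$ and $\O(1/n)$. Let $T$ be the minuscule Hecke operator from degree $1$
to degree $0$, with leg at ${\rm Spd}\,C$. The part of the Hecke stack lying over
these two strata is $[\Omega_C/G]$. So, by base change and up to a shift and a
Tate twist,
$$A:=j^*T\check\jmath_!\rho\cong(f_!{\bf 1}\otimes\rho)^\Delta,
\qquad f:Y\to{\rm Spa}\,C.$$

The ring $\mathscr Z$ acts on $\rho$ by a character $\chi$. By (a), its action on
$A$ through the Bernstein centre of $G$ is also given by $\chi$. The same holds
for $\ell$-adic sheaves, so \eqref{NALT} shows that $\chi$ is the character by
which $\mathscr Z$ acts on $\pi$.

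In $\mathscr D_{\rm mot}(C)$ we have $A=\varinjlim_KA^K$, where $K$ runs through
the compact open subgroups of $G$. Each $A^K$ carries an action of the Hecke
algebra of $K$. Applying (c), we find that
$(H^b_{\dR,c}(Y)\otimes\rho)^\Delta$ is smooth, and that its $K$-invariants are
obtained from the realization of $A^K$. Hence $\mathscr Z$ acts on it by $\chi$.

By (b), every irreducible subquotient has the same semisimple parameter as $\pi$.
This parameter is irreducible, so the subquotient is $\pi$. We conclude because
$\pi$ is projective among smooth representations of $G/\varpi^\Z$.
\end{proof}

\subsection{The action of the Weil group}
We use the Hyodo--Kato cohomology of \cite{CN,Bo}, with coefficients in $\bC$.
It satisfies \'etale descent. For a smooth projective variety over $F$, it is
obtained from $D_{\rm pst}$ of the \'etale cohomology by extending scalars to
$\bC$. For the Stein space $Y$, the group $H^b_\HK(Y)$ is a countable projective
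limit of finite-dimensional spaces, and $C\wot_{\bC}H^b_\HK(Y)\cong H^b_\dR(Y)$
is dual to $H^{2d-b}_{\dR,c}(Y)$.

\begin{theo}\label{HK}
We have $H^b_\HK(Y)[\rho]=0$ for $b\neq d$, and
$$H^d_\HK(Y)[\rho]\cong\Hom_L(\pi,M),$$
where $M$ is a $(\varphi,W_F)$-module of rank $n$ with
$\WD(M)\cong\sigma(\pi)$. The monodromy operator is zero.
\end{theo}
\begin{proof}
By prop.\,\ref{block}, the continuous dual of $H^b_\HK(Y)[\rho]$ is a submodule
of a $\pi$-isotypic $L[G]$-module, hence is $\pi$-isotypic. Therefore
$H^b_\HK(Y)[\rho]=\Hom_L(\pi,M_b)$ for a module $M_b$ on which $\varphi$, $N$ and
$W_F$ act.

Choose a torsion-free discrete cocompact subgroup
$\Gamma\subset{\rm SL}_n(F)$ \cite{BH}. The quotient $X=\Gamma\backslash Y$ is
finite \'etale over $\Gamma\backslash\Omega_C$. It is thus a smooth projective
variety \cite{Mu}, defined over $F$ together with its action of $\Delta$.

By \cite{BK}, $\pi$ is compactly induced from a finite-dimensional representation
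of an open subgroup $J$ which contains the centre and is compact modulo it. The
group $\Gamma$ acts freely on $G/J$ with finitely many orbits. So $\pi$ is a free
$L[\Gamma]$-module of finite rank $c\geq1$. The Hochschild--Serre spectral
sequences for $Y\to X$ therefore degenerate on $\rho$-parts (for the $\ell$-adic
one, see \cite{Ha}). The first gives
$$H^b_\HK(X)[\rho]\cong M_b^{\oplus c}.$$
The second, with \eqref{NALT}, shows that
$\Hom_\Delta(\rho,H^b(X,\overline\Q_\ell))$ is $\sigma(\pi)^{\oplus c}$ for $b=d$
and is zero otherwise.

In characteristic $0$, the character of $\Delta$ on $H^b(X)$ does not depend on
the cohomology theory. Hence $M_b=0$ for $b\neq d$, and $M=M_d$ is free of rank
$n$.

Let $w\in W_F$ induce a positive power of the geometric Frobenius, and let
$\delta\in\Delta$. Let $F'$ be the unramified extension of $F$ for which $w$ is a
Frobenius element. Twist the model of $X$ over $F'$ by an unramified cocycle with
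values in $\langle\delta\rangle$, so that $w$ acts on the twist as $w\delta$ acts
on $X$. Ochiai's theorem \cite[th.\,D]{Oc} says that, for a smooth proper variety,
the alternating trace of $w$ on $D_{\rm pst}$ of the $p$-adic cohomology equals
its alternating trace on $\ell$-adic cohomology. We apply it to these twists and
average over $\delta$ against the character of $\rho^*$. This gives
$$c\,{\rm Tr}(w\mid\WD(M))=c\,{\rm Tr}(w\mid\sigma(\pi)).$$

Such $w$ form a semigroup which generates $W_F$, so they are Zariski dense in any
linear image of $W_F$. Thus $\WD(M)$ has the same character as the irreducible
representation $\sigma(\pi)$, and is isomorphic to it. The kernel of $N$ is
nonzero and stable under $\varphi$ and $W_F$, so $N=0$.
\end{proof}

\section{The Drinfeld side}
In this chapter we compute the cohomology of $\BB\wot\Pi\otimes\tau^*$ on
$[\Omega_C/G]$ up to $t$-torsion. Unitarity plays no role here.

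\subsection{Cohomology of $\BB$ on a covering}
We keep the notation of the previous chapter. Let
$$\mathscr N=\Hom_L(\pi,M\otimes_{\bC}\B).$$
This is a Fr\'echet space with a continuous action of $G$, and it has no
$t$-torsion.

\begin{lemm}\label{B}
For $b\neq d$, the group $\underline H^b(Y,\BB)[\rho]$ is killed by a power of
$t$. There is a $\B$-linear injection
$\iota:\underline{\mathscr N}\to\underline H^d(Y,\BB)[\rho]$, commuting with
$\varphi$ and $W_F$, whose cokernel is killed by some $t^e$. The map
$$\beta=\iota^{-1}\circ t^e:\underline H^d(Y,\BB)[\rho]\to\underline{\mathscr N}$$
is equivariant for the condensed group $\underline G$.
\end{lemm}
\begin{proof}
Let $\RG_\B(Y)$ be the $\B$-cohomology of \cite{Bo}, obtained by applying the
d\'ecalage ${\rm L}\eta_t$ to the derived direct image of $\BB$. For a complex
$K$ in nonnegative degrees and without $t$-torsion, the term of degree $k$ of
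$K/\eta_tK$ is killed by $t^{k+1}$. So in each degree the kernel and cokernel of
$H^b_\B(Y)\to\underline H^b(Y,\BB)$ are killed by a power of $t$.

Bosco's theorem \cite[th.\,1.4]{Bo} gives a natural isomorphism of solid
complexes, compatible with Frobenius and Galois,
$$\RG_\B(Y)\cong(\RG_\HK(Y)\otimes^{\blacksquare}_{\bC}\B_{\log})^{N=0}.$$
Here $\B_{\log}=\B[u]$, and $N$ is surjective on $\B_{\log}$ with kernel $\B$. By
th.\,\ref{HK}, the $\rho$-part of the right-hand side is
$\underline{\mathscr N}[-d]$. This gives the first assertion and the map $\iota$,
which is injective because $\mathscr N$ has no $t$-torsion.

By naturality, $\beta$ commutes with each element of $G$. Let $S$ be profinite,
$g\in\underline G(S)$ and $x\in\underline H^d(Y,\BB)[\rho](S)$. Then $\beta(gx)$
and $g\beta(x)$ are two continuous maps $S\to\mathscr N$ which agree at every
point. So they are equal.
\end{proof}

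\subsection{Taking invariants under $G$}
We now drop the assumption on the action of $\varpi$.

\begin{prop}\label{Dr}
There is a $(\varphi,W_F)$-module $D$ of rank $n$, depending only on $(\pi,W)$
and satisfying $\WD(D)\cong\sigma(\pi)$, with the following properties.

{\rm (i)} For every $L$-Banach space $E$ there is an isomorphism, natural in $E$,
$$\gamma_E:H^d(\Omega_C,\BB\wot E\otimes\tau^*)[\tfrac1t]\cong
\Hom_L\big(\pi\otimes W,(D\otimes_{\bC}\B)\wot_LE\big)[\tfrac1t].$$

{\rm (ii)} For every admissible Banach representation $\Pi$ of $G$, the spaces
$\Ext^a_G(\pi\otimes W,\Pi)$ are finite-dimensional, and there are isomorphisms
$$H^i(\X,\BB\wot\Pi\otimes\tau^*)[\tfrac1t]\cong
\Ext^{i-d}_G(\pi\otimes W,\Pi)\otimes_LD\otimes_{\bC}\B[\tfrac1t].$$
They are natural in $\Pi$ and commute with $\varphi$ and $W_F$. For $i=d$, the
isomorphism is restriction to $\Omega_C$ followed by $\gamma_\Pi$.
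\end{prop}
\begin{proof}
By lemma \ref{twist} we may twist $\pi$, $\rho$ and $\Pi$ by the same unramified
character, and so assume that $\varpi$ acts trivially on $\pi$. Put
$D=M\otimes D_W$. By lemma \ref{iso} we may replace $\check W^*$ by
$W^*\otimes D_W$. Replacing $E$ by $E\otimes W^*$ and $\Pi$ by $\Pi\otimes W^*$,
which is still admissible, we are reduced to the case where $W$ is trivial and
$D=M$.

Cover $Y$ by countably many affinoids, each with an affinoid perfectoid
pro-\'etale covering. The \v Cech complex $\mathscr C^\bullet$ of $\BB$ for this
covering consists of Fr\'echet spaces. By \S\,\ref{periods}, the complex
$\RG(Y\times S,\BB\wot E)$ is computed by the continuous maps from $S$ to
$\mathscr C^\bullet\wot E$. By \S\,\ref{solid}, the cup product is therefore an
isomorphism
\begin{equation}\label{kunneth}
\underline H^b(Y,\BB)[\rho]\otimes^\blacksquare_L\underline E\cong
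\underline H^b(\Omega_C,\BB\wot E\otimes\rho^*).
\end{equation}
Together with lemma \ref{B}, this gives (i), with
$\gamma_E=t^{-e}(\beta\otimes1)$.

For $E=\Pi$, the isomorphism \eqref{kunneth} is $\underline G$-equivariant. The
Cartan--Leray spectral sequence of $\Omega_C\to\X$ reads
$$E_2^{a,b}=H^a\big(\underline G,
\underline H^b(Y,\BB)[\rho]\otimes^\blacksquare_L\underline\Pi\big)
\Longrightarrow H^{a+b}(\X,\BB\wot\Pi\otimes\rho^*).$$
By lemma \ref{B}, we have $E_2^{a,b}[\frac1t]=0$ for $b\neq d$, and
$t^{-e}\beta$ induces an isomorphism
$$E_2^{a,d}[\tfrac1t]\cong H^a_{\rm cont}(G,\mathscr N\wot_L\Pi)[\tfrac1t]$$
commuting with $\varphi$ and $W_F$.

Let $K^\bullet$ be the complex of continuous cochains of $G$ with values in
$\Hom_L(\pi,\Pi)$. It consists of Fr\'echet spaces, and the cochain complex of
$\mathscr N\wot_L\Pi$ is $K^\bullet\wot_L(M\otimes_{\bC}\B)$.

Write $\pi$ as the compact induction from $J$ of a finite-dimensional
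representation $\Lambda$. By Shapiro's lemma,
$H^a(K^\bullet)=H^a_{\rm cont}(J,\Lambda^*\otimes\Pi)$. The group $J$ contains
$K_0\times\varpi^\Z$ with finite index, for some compact open subgroup $K_0$.
Being admissible, $\Lambda^*\otimes\Pi$ has a resolution by finite sums of copies
of $\mathscr C(K_0,L)$. Hence $H^a(K^\bullet)$ is finite-dimensional.

By the open mapping theorem, the differentials of $K^\bullet$ then have closed
image. Its cohomology therefore commutes with completed tensor products, and
$$H^a_{\rm cont}(G,\mathscr N\wot_L\Pi)
=\Ext^a_G(\pi,\Pi)\otimes_LM\otimes_{\bC}\B.$$
This proves (ii). The description for $i=d$ is that of the edge map.
\end{proof}

\section{The functor $\Pi\mapsto V(\Pi)$}
In this chapter we compare the two computations and prove the theorems of the
introduction. The representation $\Pi$ is admissible and unitary.

\subsection{The comparison isomorphism}
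Put $D^i=\Ext_G^{i-d}(\pi\otimes W,\Pi)\otimes_LD$. Prop.\,\ref{LT} and
prop.\,\ref{Dr} give an isomorphism
\begin{equation}\label{comp}
V^i(\Pi)\otimes_{\Q_p}\B[\tfrac1t]\cong D^i\otimes_{\bC}\B[\tfrac1t],
\end{equation}
natural in $\Pi$ and commuting with $\varphi$ and $W_F$.

\begin{proof}[Proof of th.\,\ref{main} {\rm (i)}]
For any isocrystal $D'$ over $\bC$ we have
$(D'\otimes\B[\frac1t])^{\varphi=1}=(D'\otimes\B_{\rm cris})^{\varphi=1}$. This is
a free module over $\B_{\rm cris}^{\varphi=1}$, whose extension of scalars to
$\B_{\rm cris}$ is $D'\otimes\B_{\rm cris}$ \cite{FF}. Taking
$\varphi$-invariants in \eqref{comp} and extending scalars thus gives
$$V^i(\Pi)\otimes_{\Q_p}\B_{\rm cris}\cong D^i\otimes_{\bC}\B_{\rm cris}.$$
Small open subgroups $I\subset I_F$ act trivially on $D^i$, and then
$(V^i(\Pi)\otimes\B_{\rm cris})^I=D^i$. Being crystalline depends only on the
restriction to inertia. So $V^i(\Pi)$ is potentially crystalline, and
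$$\WD(V^i(\Pi))=\WD(D^i)=\sigma(\pi)\otimes\Ext_G^{i-d}(\pi\otimes W,\Pi).
\qedhere$$
\end{proof}

\subsection{Hodge--Tate weights}
\begin{proof}[Proof of th.\,\ref{main} {\rm (ii)}]
Suppose that $-j\notin\{h_{\kappa,1},\dots,h_{\kappa,n}\}$. The complex of lemma
\ref{kostant} is computed by an exact complex of Banach spaces. It remains exact
after completed tensor product with $\mathscr C(S,\Pi)$, for any profinite $S$.
By descent,
$$\RG([\Omega_{\breve F}/G],\widehat\O(j)\wot\Pi\otimes\tau^*)_\kappa=0.$$
By prop.\,\ref{LT}, the cohomology of this complex is the abutment of a spectral
sequence with terms $H^a(I_F,V^i(\Pi)\otimes C(j))_\kappa$. These vanish for
$a\geq2$, by Tate's theorem and part (i). So the sequence degenerates, and
$(V^i(\Pi)\otimes C(j))^{I_F}_\kappa=0$. Thus $-j$ is not a $\kappa$-labelled
weight.

Let $a_\kappa$ be the sum of the $\kappa$-labelled weights of $V(\Pi)$, and let
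$\omega$ be the central character of $\pi$. By part (i) and class field theory,
$$\det V(\Pi)=\big(\omega\,|\cdot|^{-nd/2}\big)^m\prod\nolimits_\kappa\kappa^{a_\kappa}.$$
This character is unitary. So is the central character
$\omega\prod_\kappa\kappa^{\sum_j\lambda_{\kappa,j}}$ of $\pi\otimes W$.
Comparing valuations at $\varpi$ gives
$$\sum\nolimits_\kappa a_\kappa
=m\Big(\sum\nolimits_{\kappa,j}\lambda_{\kappa,j}-[F:\Q_p]\tfrac{nd}2\Big)
=m\sum\nolimits_{\kappa,j}h_{\kappa,j}.\qedhere$$
\end{proof}

\subsection{\'Etale cohomology of the tower}
By definition, $H^d_\et(\Omega_C,\tau^*)$ is the cohomology of an invariant
lattice in $\tau^*$, with $p$ inverted.

\begin{proof}[Proof of th.\,\ref{etale}]
A linear form $\xi\in\Pi^*$ is bounded on $\Pi^\circ$. Up to a power of $p$, it
therefore defines on $\Omega_C$ a morphism from the sheaf $E^\circ$ to the lattice
in $\tau^*$. We obtain a $W_F\times G$-equivariant map
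$$V(\Pi)\otimes_L\Pi^*\to H^d_\et(\Omega_C,\tau^*),\qquad
v\otimes\xi\mapsto\xi_*(v|_{\Omega_C}).$$
Compose it with the map to $H^d(\Omega_C,\BB\otimes\tau^*)$ and then with
$\gamma_L$.

Let $u_1,\dots,u_m$ be a basis of $\Hom_G(\pi\otimes W,\Pi)$. Write the image of
$v$ under \eqref{comp} as $\sum_k u_k\otimes x_k(v)$, with
$x_k(v)\in D\otimes\B[\frac1t]$. By the last assertion of prop.\,\ref{Dr} and the
naturality of $\gamma_E$, our composite is
$$v\otimes\xi\mapsto\sum\nolimits_k(\xi\circ u_k)\otimes x_k(v).$$

Since $\pi\otimes W$ is absolutely irreducible, the map
$\oplus u_k:(\pi\otimes W)^{\oplus m}\to\Pi$ is injective. Fix a nonzero
$y\in\pi\otimes W$. By the Hahn--Banach theorem, the values $\xi(u_k(y))$ can be
prescribed arbitrarily. So if $v\otimes\xi$ maps to $0$ for all $\xi$, then all
the $x_k(v)$ vanish, and $v=0$. This proves the first assertion.

If $m=1$ and $u_1$ has dense image, the composite is the tensor product of the
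injections $v\mapsto x_1(v)$ and $\xi\mapsto\xi\circ u_1$. It is therefore
injective.
\end{proof}

\subsection{Local--global compatibility}\label{global}
We work in the setting of \cite[th.\,6.50]{RZ} and \cite{Ha}. Let $\bf H$ be a
unitary similitude group over $\Q$, compact modulo its centre at infinity, with a
factor $G$ at a place $v\mid p$. It has an inner form with factor $\cG$ at $v$
and signature $(1,d)$ at one infinite place, whose Shimura varieties ${\rm Sh}$
are uniformized by the Drinfeld tower.

Let $U^v$ be a sufficiently small level away from this factor, and put
$$\mathscr S={\bf H}(\Q)\backslash{\bf H}(\A_f)/U^v,\qquad
\widehat S=\mathscr C(\mathscr S,L).$$
Then $\widehat S$ is an admissible unitary representation of $G$. Let
$\mathfrak p$ be a system of eigenvalues for the unramified Hecke operators and
for the centre. We recall two facts.

$\bullet$ (\cite[th.\,6.50]{RZ}.) The Shimura variety of level $U^v\check K$,
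over $C$, is $(\M_\infty/\check K\times\mathscr S)/G$. This identification
respects the Hecke operators and $\cG$. It respects the action of $W_F$ up to an
unramified twist by a central element.

$\bullet$ (Kottwitz \cite{Kt}, Harris--Taylor \cite{HT}.) If $\mathfrak p$ occurs
in the cohomology of ${\rm Sh}$ with algebraic coefficients, the Galois
constituents of its eigenspace are constituents of a semisimple $n$-dimensional
representation $r_{\mathfrak p}$.

We write $r_v$ for the restriction of $r_{\mathfrak p}$ to $G_F$, normalized by
the unramified twist of the first fact.

\begin{proof}[Proof of th.\,\ref{norm}]
The morphism $[(\M_\infty\times\mathscr S)/(G\times\cG)]\to\X$ is pro-\'etale with
profinite fibre $\mathscr S$. The direct image of $\tau^*$ under it is
$\widehat S\otimes\tau^*$. Hence, if $X$ is the Shimura variety of level
$U^v\cG_0$ and $\Z=\cG/\cG_0$, we have exact sequences
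$$0\to H^{i-1}(X_C,\tau^*)_\Z\to V^i(\widehat S)\to H^i(X_C,\tau^*)^\Z\to0.$$
By th.\,\ref{main}, $V^{d-1}(\widehat S)=0$. So the finite-dimensional space
$H^{d-1}(X_C,\tau^*)$ has no $\Z$-invariants, and therefore no coinvariants. Thus
$V(\widehat S)$ embeds in $H^d(X_C,\tau^*)$.

The closed subrepresentation $\Pi$ of $\widehat S$ is admissible and has
$m\geq1$. By th.\,\ref{main}, $V(\Pi)$ is nonzero and embeds in $V(\widehat S)$.
By functoriality, its image lies in the eigenspace of $\mathfrak p$.

Every Jordan--H\"older factor of $V(\Pi)$ is therefore a constituent of $r_v$.
Its Weil--Deligne representation is a multiple of $\sigma(\pi)$, so its dimension
is at least $n$. It is thus isomorphic to $r_v$. Finally, $\Pi$ is the completion
of $\pi\otimes W$ for the induced norm, and $V(\Pi)$ depends only on $\Pi$.
\end{proof}

\end{document}
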